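\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\St}{\mathrm{St}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Cond}{\mathbf{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\ud}{\,\mathrm{d}}

\title{Subconvexity for Triple Product $L$-functions: Arbitrary Squarefree Levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

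\begin{document}

\begin{abstract}
We prove a subconvex bound for the central triple product $L$-value of three holomorphic newforms of fixed weights and arbitrary squarefree levels. All three forms vary, and nothing is assumed about the sizes or the common factors of their levels. We obtain the same result for the Rankin--Selberg $L$-function of two newforms. The proof combines Kwan's generalization of Motohashi's formula, for a varying form on $\PGL_3$, with an amplification argument whose saving comes from a zero density estimate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main Results}

Kwan's spectral reciprocity formula \cite{Kw}, in the adelic form given by Wu \cite{Wu1}, evaluates first moments of $L(1/2,\Pi\times\rho)$, where $\Pi$ is a cuspidal representation of $\PGL_3$ and $\rho$ ranges over the spectrum of $\PGL_2$. Wu's bounds \cite{Wu2} for the non-archimedean weight functions are designed for a fixed $\Pi$, and lose a power of its conductor. Here we let $\Pi$ be the adjoint lift of a varying newform, and choose weights which lose nothing at its ramified places. This is one of the tools with which we solve the subconvexity problem for triple products in the squarefree level aspect.

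By a \emph{newform} we always mean a holomorphic cuspidal Hecke newform over $\Q$ with trivial nebentypus and \emph{squarefree} level. We identify it with the automorphic representation of $\PGL_2(\A)$ that it generates.

\begin{theorem}\label{thm:Main}
There is an absolute constant $\delta>0$ with the following property. Let $\pi_1,\pi_2,\pi_3$ be any newforms, of levels $q_1,q_2,q_3$. Put $P=\mathrm{lcm}(q_1,q_2,q_3)$ and $d=\gcd(q_1,q_2,q_3)$, so that the triple product has conductor $P^4d$. Then
$$L(1/2,\pi_1\times\pi_2\times\pi_3)\ll (P^4d)^{\frac14-\delta}.$$
The implied constant depends only on the weights.
\end{theorem}

\begin{theorem}\label{thm:RS}
There is an absolute constant $\delta>0$ with the following property. Let $\pi_2,\pi_3$ be any newforms, and let $P$ be the least common multiple of their levels, so that $\pi_2\times\pi_3$ has conductor $P^2$. Then for $t\in\R$
$$L(1/2+it,\pi_2\times\pi_3)\ll (P^2)^{\frac14-\delta}.$$
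The implied constant depends only on $t$ and the weights.
\end{theorem}

For example, the theorems apply uniformly to all triples, and all pairs, of semistable elliptic curves over $\Q$.

\begin{remark}
For one varying form see \cite{KMV,Ve,MV}, and for two forms of coprime levels see \cite{HM,HT}. The closest earlier work is that of Hu--Michel--Nelson \cite{HMN}, which allows number fields and general conductors. For triple products it assumes that two of the conductors are coprime. For squarefree levels its saving comes only from primes dividing exactly one of the levels. It therefore does not cover the levels $(p,p',pp')$ or $(bc,ca,ab)$ in Theorem \ref{thm:Main}, nor two forms of the same level in Theorem \ref{thm:RS}.
\end{remark}

\begin{remark}
We need two auxiliary bounds for adjoint lifts, Propositions \ref{prop:GL1} and \ref{prop:GL2}. A bound of the first kind is the subject of Munshi's preprint \cite{Mu}; see \cite{Mi} for other local types. At prime level, Nelson \cite{Ne19} reduced twists by $\PGL_2$ to twists by $\GL_1$ using the metaplectic group, and Buttcane--Khan \cite{BK} bounded a first moment like ours. We require all squarefree levels and polynomial dependence on the twist, so we prove these inputs in full.
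\end{remark}

\begin{remark}
We do not treat Maass forms, non-squarefree levels or other number fields. We have not computed $\delta$. The implied constants are ineffective because Siegel's theorem is used.
\end{remark}

\subsection{Notation and Convention}\label{sec:Not}

The letters $A$ and $\delta$ denote a large and a small positive absolute constant, which may change at each occurrence. Implied constants may depend on $\eps$, on an arbitrarily large exponent $M$, and on the weights of the newforms. A bounded factor at each prime dividing $q$ is absorbed into $q^\eps$.

We write $U$ for the upper triangular unipotent subgroup of $\GL_n$, $n_{ij}(x)$ for the elementary matrices, and $\psi$ for the standard character of $\Q\backslash\A$. The group $\GL_{n-1}$ is embedded in the upper left corner of $\GL_n$. The subgroups $K_0(p^c)$ and $K_1(p^c)$ of $\GL_n(\Z_p)$ have last row congruent modulo $p^c$ to $(0,\dots,0,*)$ and $(0,\dots,0,1)$, and $\Vol(\GL_n(\Z_p))=1$. Averaging over a compact group $K$ is denoted by $\E_K$. We write $\Cond(\cdot)$ for the analytic conductor. $L$-functions do not include archimedean factors.

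If $\pi$ is a newform of level $q$, then $\Pi=\Ad\pi$ is a self-dual cuspidal representation of $\PGL_3(\A)$ \cite{GJ}. It is tempered by Deligne's theorem, it is the Steinberg representation $\St$ at $p\mid q$, and $\Pi_\infty$ depends only on the weight. Besides Rankin--Selberg theory and the convexity bound we use the following facts.

\begin{itemize}
\item[(F1)] Let $\tau$ be a fixed generic tempered representation of $\GL_n(\R)$. Every element of $C_c^\infty(U\backslash\GL_{n-1}(\R),\psi)$ is the restriction of the Whittaker function of a unique smooth vector, which depends continuously on it \cite{Ja10}. For diagonal $t$ and orthogonal $k$ one has $W(tk)\ll\mathcal S(W)\delta_B(t)^{1/2-\eps}\prod_i(1+|t_i/t_{i+1}|)^{-M}$, where $\mathcal S$ is a Sobolev norm. For flat sections of principal series, $W$ is holomorphic in the parameter and the corresponding bounds are locally uniform \cite{Ja09}.
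\item[(F2)] A generic representation of $\GL_n(\Q_p)$ of conductor $p^c$ has a unique $K_1(p^c)$-fixed line, and no $K_1(p^{c-1})$-fixed vector \cite{JPSS}. On $\diag(t_1,\dots,t_{n-1},1)$ its Whittaker newvector is given by Shintani's formula, with the parameters of the $L$-factor padded by zeros \cite{Miy}.
\item[(F3)] Let $\rho$ be cuspidal on $\PGL_2(\A)$. The Ramanujan bound holds with exponent $7/64$ \cite{KS}. We have $L(1,\Ad\rho)=\Cond(\rho)^{o(1)}$, and $L(s,\rho),L(s,\Ad\rho)\ll\Cond(\rho)^\eps$ for $\Re s\geq1+\eps$ \cite{HL,LiX}. Moreover $L(1/2,\Ad\pi\times\rho)\geq0$ \cite{La}. Finally $L(1/2,\rho)\ll\Cond(\rho)^{1/4-\delta}$, also for unitary Eisenstein $\rho$ \cite{MV}.
\item[(F4)] For $n\leq3$, at most $O(Q^{A\kappa})$ cuspidal representations of $\GL_n(\A)$ with central character of finite order and analytic conductor at most $Q$ have an $L$-function which vanishes somewhere in $\Re s\geq1-\kappa$, $|\Im s|\leq Q$ \cite{BTZ}; see also \cite{KM}.
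\end{itemize}

Let $T_m$ be the Hecke operator on $\PGL_2$, normalized to have eigenvalue $\lambda_\rho(m)$. Suppose we are given a cuspidal $\rho_0$, a multiple $D$ of its conductor, and a large $\Lambda\geq D^\eps$. Since $\lambda(\ell)^2-\lambda(\ell^2)=1$, there is $j\in\{1,2\}$ such that $|\lambda_{\rho_0}(\ell^j)|\geq1/2$ for at least half of the primes $\ell\in[\Lambda,2\Lambda]$ not dividing $D$. Summing over these primes with suitable signs gives the usual amplifier $\mathcal A=\sum\pm T_{\ell^j}$. Its eigenvalue on $\rho_0$ is $\gg\Lambda^{1-\eps}$, and
\begin{equation}\label{eq:Amp}
\mathcal A^2=c_1+\sum_{1<m\leq4\Lambda^2,\ (m,D)=1}c_mT_{m^j},\qquad c_1\ll\Lambda,\quad |c_m|\leq2\ \ (m>1),\quad \sum_{m>1}|c_m|m^{-j/2}\ll\Lambda.
\end{equation}

\subsection{Outline of Proof}

By Ichino's formula the $L$-value is essentially $P|I|^2$, where $I=\int\varphi_1\varphi_2\varphi_3$ is a period of unit newvectors. Every triple of levels falls into one of three cases.

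\emph{(i) The common divisor $d$ is large.} We bound $I$ by a fourth moment of the $\varphi_i$. As in \cite{BKY,BK}, this is controlled by the first moment of $L(1/2,\Ad\pi_i\times\rho)$ and subconvexity for $L(1/2,\rho)$.

\emph{(ii) Two of the levels are far from dividing each other.} The model case is $(bc,ca,ab)$, and it needs the main new idea. We amplify $\pi_3$. The method of \cite{Ve,MV} would now require an equidistribution statement, in which the test functions have large level. We avoid it by taking absolute values in the amplifier and applying Cauchy--Schwarz once more. What remains is a sum of the Hecke operators $T_{m^j}$ over \emph{all} $m$, acting on partial averages of $\varphi_i$ times a conjugate translate of itself (Lemma \ref{lem:CS}). The Ramanujan conjecture for these operators would give exactly the convexity bound. But by (F4) the sum of $\lambda_\rho(m^j)$ has cancellation for all but a few cusp forms $\rho$. So it suffices to show that no single $\rho$ carries much of the spectral measure, and that the continuous spectrum does not either. Both follow from subconvexity on $\GL_2$.

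\emph{(iii) One level is small.} The method of \cite{Ve,MV} applies, given a subconvex bound for $L(1/2,\Ad\pi\times\rho)$ in the level of $\pi$.

The inputs for (i) and (iii) come from one twisted first moment, treated in \S\ref{sec:Mom} by the period of Kwan and Wu. Its dual side involves $L(1/2+it,\Ad\pi\otimes\chi)$. We bound this in \S\ref{sec:GL1} by a $\GL_4\times\GL_3$ period, amplifying an Eisenstein series on $\GL_4$ in the manner of \cite{Ne21,HN}. Those works use microlocalized vectors, which the Steinberg representation lacks. We use a parahoric-fixed vector instead (Lemma \ref{lem:Test}), and a transversality statement over $\F_p$ (Lemma \ref{lem:Trans}).

\section{Local Computations at Steinberg Places}

\subsection{The Iwahori Vector}

Let $I\subset\GL_3(\Z_p)$ consist of the matrices which are upper triangular modulo $p$. Define $g_p$ on column vectors by $e_1\mapsto p^2e_2$, $e_2\mapsto pe_1$, $e_3\mapsto pe_3$, and put
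$$I^*:=g_p^{-1}Ig_p=\begin{pmatrix}\Z_p&\Z_p&p^{-1}\Z_p\\ p\Z_p&\Z_p&\Z_p\\ p^2\Z_p&p\Z_p&\Z_p\end{pmatrix}^{\times}.$$
Let $W^*$ be the Whittaker function of the $I^*$-fixed vector of $\St$. For a monomial matrix $g$, let $p^a\Z_p$, $p^b\Z_p$, $p^c\Z_p$ be the ranges of the $(1,2)$, $(2,3)$, $(1,3)$ entries of $U\cap gI^*g^{-1}$. The next formula is well known; compare \cite{LiJ}.

\begin{lemma}\label{lem:W}
We can normalize $W^*(1)=1$. Then $W^*(g)=\pm p^{-(a+b+c+1)}$ if $a,b\geq0$, and $W^*(g)=0$ otherwise.
\end{lemma}
\begin{proof}
The vectors $gW^*$ correspond to the chambers of the standard apartment. If $a<0$ or $b<0$, then $\psi$ is non-trivial on $U\cap gI^*g^{-1}$, so $W^*(g)=0$. In $\St$, the vectors attached to the $p+1$ chambers containing a given panel sum to zero. Take two adjacent chambers with $a,b\geq0$. Their values of $a+b+c$ differ by one, and the other $p-1$ chambers are translates of the one with larger $a+b+c$ by elements of $U$ on which $\psi$ is trivial. So increasing $a+b+c$ by one multiplies the Whittaker value by $-1/p$. These values are not all zero, since the monomial matrices represent $U\backslash\GL_3/I^*$.
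\end{proof}

The double cosets $U\backslash\GL_2(\Q_p)/K_0(p)$ are represented by $\diag(p^m,p^n)$, with $(a,b,c)=(m-n,n,m-1)$, and by its product with the Weyl element, with $(a,b,c)=(m-n+1,n-1,m)$. Each has measure $p^a/(p+1)$. Therefore, summing over the representatives $g$,
\begin{equation}\label{eq:Wsum}
\sum_{g\neq1}p^a|W^*(g)|\ll p^{-1},\qquad \|W^*\|^2:=\int_{U\backslash\GL_2}|W^*|^2\ll p^{-1}.
\end{equation}

\subsection{Weight Functions}

For a Whittaker function $W$ on $\GL_3(\Q_v)$ and a generic unitary representation $\rho_v$ of $\PGL_2(\Q_v)$ put
\begin{equation}\label{eq:Wt}
h(W,\rho_v):=\sum_{W'}W'(1)\int_{U\backslash\GL_2(\Q_v)}W(g)\overline{W'(g)}\ud g,
\end{equation}
where $W'$ runs over an orthonormal basis of the Whittaker model of $\rho_v$ for the Kirillov norm.

\begin{lemma}\label{lem:Wt}
There is an absolute $p_0$ such that the following holds for $p\geq p_0$ and every local component $\rho_p$ of a cuspidal or unitary Eisenstein representation. We have $h(W^*,\rho_p)\geq0$, and $h(W^*,\rho_p)\gg p^{-1}$ if the conductor of $\rho_p$ divides $p$.
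\end{lemma}
\begin{proof}
Only the $K_0(p)$-fixed vectors contribute, so we may assume that the conductor divides $p$. Let $\mathcal K(g)=\sum W'(1)\overline{W'(g)}$, summed over a basis of these vectors; there are at most two terms. Then $(p+1)h=\sum_gp^aW^*(g)\mathcal K(g)$. For monomial $g$ the vector $gW'$ is fixed by the diagonal units, so $|W'(g)|\leq1$ and $|\mathcal K(g)|\leq2$. The anti-unitary involution $W'\mapsto\overline{W'(\diag(-1,1)\,\cdot)}$ shows that $\mathcal K(g)$ is real. The newvector alone gives $\mathcal K(1)\geq1/2$ for large $p$. Now apply \eqref{eq:Wsum}.
\end{proof}

\subsection{Test Vectors for $\GL_4\times\GL_3$}

Let $H=\GL_3$ act on $V=\langle e_1,e_2,e_3\rangle$. For $x\in V$ let $n(x)\in\GL_4$ fix $V$ and send $e_4$ to $e_4+x$. Let $J\subset\PGL_4(\Z_p)$ be the stabilizer of the plane $L_0=\langle e_1,e_2+e_4\rangle\subset\F_p^4$.

Let $\tau$ be an unramified tempered representation of $\PGL_4(\Q_p)$, with spherical $\overline\psi$-Whittaker function $W_0$ normalized by $W_0(1)=1$. Let $\sigma=\St\otimes\mu$ with $\mu$ unitary and unramified, and write $W^*_\mu=W^*\cdot\mu\circ\det$. Put
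$$Z(s,W,W')=\int_{U\backslash H}W(h)W'(h)|\det h|^s\ud h.$$

\begin{lemma}\label{lem:Test}
There is a $J$-fixed sum $w$ of translates of $W_0$ such that $\|w\|^2\ll p^3\|W_0\|^2$ and
$$Z(s,w,g_pW^*_\mu)=\frac{p^{3+4s}}{(p^2-1)(p^2+p+1)}\,L(1/2+s,\tau\times\sigma).$$
\end{lemma}
\begin{proof}
For a lattice $\mathcal L=g\Z_p^4$ write $W_{\mathcal L}=gW_0$. Consider the lattices
$$\mathcal L=\{y\in\Z_p^4:\eta(y)\in p\Z_p\}+\Z_p\,p^{-1}\lambda,$$
where $\lambda$ is a primitive vector and $\eta$ a primitive covector with $\lambda\in L_0\subset\ker\eta$ modulo $p$. There are $p(p+1)^2$ of them, and $J$ permutes them. Let $w$ be the sum of the $W_{\mathcal L}$. The relative position of two distinct such lattices is a bounded non-zero coweight of sum zero. Hence Harish-Chandra's bound gives $\langle W_{\mathcal L},W_{\mathcal L'}\rangle\ll p^{-3}\|W_0\|^2$, and the bound for $\|w\|$ follows.

Call a function on $H$ \emph{shallow} if it is right invariant under a conjugate of $K_1(p)$ or of its transpose. Since $\sigma$ and its dual have conductor $p^2$, shallow functions have zero zeta integral against $\sigma$.

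Up to a scalar, any lattice has the form $\mathcal L'+\Z_p(e_4+x)$ with $\mathcal L'$ a lattice in $V$. If $px\in\mathcal L'$, the associated Whittaker function is shallow. For our lattices this happens unless the last coordinates $\lambda_4$ and $\eta_4$ are both units. The remaining $p^3$ lattices are translates of the one with $\lambda=e_2+e_4$ and $\eta(y)=y_4-y_2$ by elements of $I$, namely by products of $n_{12}(\Z_p)$, $n_{23}(\Z_p)$ and $\diag(1,1+p\Z_p,1)$. That lattice is $p^{-1}g_pn(x_0)\Z_p^4$ with $x_0=p^{-2}e_1$. As $g_pW_\mu^*$ is $I$-fixed, we get
$$Z(s,w,g_pW^*_\mu)=p^{3+4s}Z(s,n(x_0)W_0,W^*_\mu).$$

Let $Z[i,j,k]$ be the integral $Z(s,W_0,W_\mu^*)$ restricted to those $h$ whose last row lies in $p^i\Z_p\times p^j\Z_p\times p^k\Z_p$. Let $Z[i,j,*]$ be its analogue with last entry a unit. Average $Z(s,n(x)W_0,W^*_\mu)$ over $x\in p^{-2}\Z_pe_1+p^{-1}\Z_pe_2$. Those $x$ whose first coordinate has valuation $-2$ lie in the orbit of $x_0$ under $I^*\cap\GL_3(\Z_p)$, and the others give shallow functions. Hence
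$$(1-p^{-1})Z(s,n(x_0)W_0,W^*_\mu)=Z[2,1,0]=Z[2,1,*]=pZ[2,2,*].$$
The second equality holds because $Z[2,1,1]$ is the integral of a shallow function. The third follows from invariance under $n_{32}(p\Z_p)$.

In $Z[2,2,*]$ we may replace $W_\mu^*$ by its average over $K_0(p^2)$, which is a multiple of the newvector. The multiple is the mean of $W^*$ over $\GL_2(\Z_p)$, which is $(p+1)^{-1}$ by Lemma \ref{lem:W}. By (F2) and Cauchy's identity,
$$Z[2,2,*]=(p+1)^{-1}\Vol(K_0(p^2))L(1/2+s,\tau\times\sigma).$$
We conclude since $\Vol(K_0(p^2))^{-1}=p^2(p^2+p+1)$.
\end{proof}

\subsection{Transversality over the Residue Field}

We now work over $\F_p$ and give all finite sets their probability measures. A plane $L\subset\F_p^4$ is \emph{generic} if $e_4\notin L$ and $L\not\subset V$. The generic planes form the $H(\F_p)$-orbit of $L_0$, and are a positive proportion of all planes. Such an $L$ determines the flag $L\cap V\subset(L+\F_pe_4)\cap V$ in $V$. For a function $b$ on flags, let $\tilde b$ be its pull-back to the generic planes, extended by zero. We call $b$ \emph{harmonic} if it sums to zero over the flags with any given line, and over the flags with any given plane.

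Let $\gamma\in\GL_4(\F_p)$. Write the last column of $\gamma$ as $(u,\alpha)$ and the last row of $\gamma^{-1}$ as $(\eta,\beta)$, with $u\in V$ and $\eta\in V^*$. If $\eta\neq0$, call a flag \emph{special} when its line lies in $\ker\eta$. If $\eta=0$, call it special when its plane contains $u$.

\begin{lemma}\label{lem:Trans}
Suppose that $\alpha\beta\neq0$ and $(u,\eta)\neq(0,0)$. There are operators $\mathcal T_1,\mathcal T_2$ with $\|\mathcal T_1\|\ll p^{-1/4}$ and $\|\mathcal T_2\|\ll1$ such that for all harmonic $b,b'$
$$\langle\tilde b,\gamma\tilde b'\rangle=\langle\mathcal T_1b,b'\rangle+\langle\mathcal T_2(1_{\mathrm{special}}\,b),b'\rangle.$$
\end{lemma}
\begin{proof}
By duality we may assume $\eta\neq0$, and we may assume that $p$ is large. Let $Z=\{\diag(1,1,1,*)\}$ and $Z'=\gamma Z\gamma^{-1}$. These groups fix $\tilde b$ and $\gamma\tilde b'$ respectively. Extend $\eta$ by $\eta(e_4)=0$, and let $N$ be the group of maps $y\mapsto y+s\eta(y)e_4$, $s\in\F_p$.

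\smallskip
\noindent\textbf{Claim.} There is a group $\mathcal G$ containing $Z,Z',N$ such that $\|\E_{Z'}\E_Z\|\ll p^{-1/4}$ in each of its non-trivial irreducible representations.

\smallskip
(a) Suppose $\eta(u)\neq0$. Take $\mathcal G=\GL(\langle e_4,u\rangle)$, acting trivially on $V\cap\ker\eta$. Non-trivial characters of $\mathcal G$ are non-trivial on $Z$. The other irreducible representations have dimension at least $p-1$. Since $\alpha\beta\neq0$, the images of $Z$ and $Z'$ in $\PGL_2(\F_p)$ are split tori with disjoint pairs of fixed points $\{0,\infty\}$ and $\{x_1,x_2\}$.

The equation $z_1z_1'z_2z_2'=1$, with $z_i\in Z$ and $z_i'\in Z'$, has $O(p)$ solutions in $\PGL_2(\F_p)$. Indeed, view $z_2$ and $z_1^{-1}$ as multiplications by $y$ and $y'$. Then $z_1'$ fixes $x_i$ and sends $yx_i$ to $y'x_i$. The cross-ratio of $(x_1,x_2;yx_1,yx_2)$ is a non-constant function of $y$ of degree two. So in general $y$ leaves two choices for $y'$, and these determine $z_1'$. For the at most three $y$ with $yx_i\in\{x_1,x_2\}$ for some $i$, the element $z_1'$ determines $y'$. In all cases $z_2'$ is then determined.

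It follows that $(\E_Z\E_{Z'})^2$ has trace $O(p^3\cdot p^{-4}\cdot p)=O(1)$ on the representation induced from any character of the centre. An irreducible representation with this central character occurs there with multiplicity equal to its dimension. Thus $\|\E_{Z'}\E_Z\|^4\ll p^{-1}$.

(b) Suppose $\eta(u)=0$. Let $\mathcal N$ be generated by $N$ and the maps $y\mapsto y+sy_4u$. It equals $N$ if $u=0$, and is a Heisenberg group otherwise. The group $Z$ scales its two generating subgroups by $z$ and $z^{-1}$. We have $Z'=nZn^{-1}$, where $n$ is the product of the two maps with $s=-\beta^{-1}$ and $s=\alpha^{-1}$. Take $\mathcal G=Z\ltimes\mathcal N$. We must bound the matrix coefficients of $n$ between $Z$-fixed unit vectors.

In a representation induced from a non-trivial character of $\mathcal N$, the coefficient is $(p-1)^{-1}\sum_ze^{2\pi i(c_1z+c_2z^{-1})/p}$ with $(c_1,c_2)\neq0$. In the Schr\"odinger model on $\F_p$, the $Z$-fixed vectors lie in the span of one multiplicative character $\chi$ and the point mass at $0$. Coefficients involving the point mass are trivially $O(p^{-1/2})$. The other has the modulus of $(p-1)^{-1}\sum_x\chi(x+1)\overline\chi(x)e^{2\pi icx/p}$ with $c\neq0$. Weil's bound gives $O(p^{-1/2})$ for both sums, and the Claim follows.

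\smallskip
We now write $\langle\tilde b,\gamma\tilde b'\rangle=\langle(\E_{Z'}\E_Z-\E_{\mathcal G})\tilde b,\gamma\tilde b'\rangle+\langle\E_{\mathcal G}\E_N\tilde b,\gamma\tilde b'\rangle$. It remains to see that $\E_N\tilde b$ is a bounded linear function of $1_{\mathrm{special}}\,b$. The planes which contain $e_4$ or meet $V\cap\ker\eta$ form an $N$-stable set, on which $\tilde b$ involves only special flags. Any other $L$ is generic. Let $L'$ be the plane of its flag, and let $l_0=L'\cap\ker\eta$. The flags of the planes in $NL$ are the $p$ flags $(l,L')$ with $l\neq l_0$. So harmonicity gives $\E_N\tilde b(L)=-b(l_0,L')/p$, and $(l_0,L')$ is special.
\end{proof}

\section{Adjoint Lifts: Twists by Characters}\label{sec:GL1}

In this section and the next, $\pi$ is a newform of level $q$ and $\Pi=\Ad\pi$.

\subsection{Choice of Test Functions}

Let $\chi$ be a primitive Dirichlet character of conductor $r$, and let $t\in\R$. Put $R=r(2+|t|)$, $\sigma=\Pi\otimes\chi$ and $q_0=q/(q,r)$. We allow losses of $R^A$, so we need not distinguish $q_0$ from $q$ in estimates. We assume $R\leq q^{\eta_0}$ for a very small $\eta_0$, as otherwise the bound we seek follows from convexity.

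Let $G=\PGL_4\supset H=\GL_3$. Our parameters are
$$\Delta=q^{-\eta_1},\quad Y=q^{\eta_2},\quad \Lambda=q^{\eta_3},\quad X_0=q^{\eta_4},$$
where $\eta_4$ is small and each $\eta_i$ is sufficiently small in terms of $\eta_{i+1}$. Let $\nu\in(i\R)^4$, with $\sum\nu_j=0$, range over a box of volume $\asymp\Delta^3$ on which $\nu_j\ll\Delta$ and $|\nu_i-\nu_j|\asymp\Delta$ for $i\neq j$. We choose a cusp form $\varphi\in\sigma$ with Whittaker function $\otimes W_v'$, a vector $w_\nu=\otimes w_v$ in the principal series of $G(\A)$ with parameter $\nu$, and a function $f=\otimes f_v$ on $G(\A)$.

\begin{itemize}
\item For $p\nmid qr$ all data are spherical.
\item For $p\mid q_0$ take $W'_p=g_pW^*_\mu$ and $f_p=1_J/\Vol(J)$. Form $w_p$ from the spherical section as in Lemma \ref{lem:Test}.
\item For $p\mid r$ let $p^c$ be the conductor of $\sigma_p$, and let $W_p'$ be the newvector. Let $w_p$ be the average of $\psi(x_3)n(x)$ over $x\in p^{-c}\Z_p^3$, applied to the spherical section. This cuts $W_0|_H$ down to the matrices with last row $\equiv(0,0,1)$ modulo $p^c$. By (F2) the zeta integral is $\Vol(K_1(p^c))$ times the $L$-factor, as in \cite{BKL}. Let $f_p$ be the idempotent of the principal congruence subgroup of level $p^{2c}$.
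\item Fix $W'_\infty$ with $W_\infty'(1)=1$. By (F1), take a flat section $w_\infty$ whose Whittaker function at $\nu=0$ restricts to a bump function on $U\backslash H(\R)$ around $1$, of radius a small multiple of $R^{-1}$. Let $f_\infty$ be a bump function of mass one and radius $R^{-A}$. Each Sobolev norm of $w_\infty$ is polynomial in $R$. So $Z_\infty(s):=Z(s,f_\infty w_\infty,W'_\infty)$ satisfies $|Z_\infty(it)|\gg R^{-A}$ throughout our box, and $Z_\infty(s)\ll R^A$ for $|\Re s|\leq1/8$.
\end{itemize}

We have $\|w_\nu\|^2\ll R^Aq^{3+\eps}$. Let $E_\nu$ be the Eisenstein series of $fw_\nu$. Its degenerate Fourier terms are orthogonal to cusp forms on $H$, so its integral against $\varphi|\det|^s$ unfolds as usual. By Lemma \ref{lem:Test} it equals
\begin{equation}\label{eq:Per}
\mathcal P(s,\nu)=c\,q_0^{4s}Z_\infty(s)\prod_{i<j}\zeta(1+\nu_i-\nu_j)^{-1}\prod_{j=1}^4L(1/2+s+\nu_j,\sigma),\qquad c=q^{-1+o(1)}R^{O(1)}.
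\end{equation}
Convexity gives $\mathcal P(it+s,\nu)\ll(R+|s|)^Aq^{1+\eps}$ for $|\Re s|\leq1/8$.

Fix a smooth function $v_0$ which is $1$ on $(0,1]$ and $0$ on $[2,\infty)$. Put
$$\Phi_0(h)=\varphi(h)|\det h|^{it}\bigl(v_0(|\det h|/Y)-v_0(|\det h|Y)\bigr).$$
By Mellin inversion and shifts to $\Re s=\pm1/8$, as in \cite[\S5.1.4]{MV},
\begin{equation}\label{eq:AFE}
\mathcal P(it,\nu)=\int_{[H]}E_\nu\Phi_0+O(R^Aq^{1+\eps}Y^{-1/8}),\qquad [H]=H(\Q)\backslash H(\A).
\end{equation}

\subsection{Distribution of Mass}

\begin{lemma}\label{lem:Mass}
Let $X>0$ and $e\mid q_0$. Consider the $h\in[H]$ with $|\det h|=1$ for which some non-zero rational row vector $\eta$ satisfies $|\eta h_\infty|\leq X^{-1}$ and $\eta h_{\mathrm{fin}}\in e\widehat\Z\times\widehat\Z^2$. The integral of $|\varphi|^2$ over this set is
$$\ll R^Aq^{-1+\eps}X^{-3-3\eps}e^{-1}.$$
The same holds for column vectors $u$ with $|h_\infty^{-1}u|\leq X^{-1}$ and $h_{\mathrm{fin}}^{-1}u\in\widehat\Z^2\times e\widehat\Z$.
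\end{lemma}
\begin{proof}
Let $\phi$ be the product of a Gaussian and the characteristic function of $e\widehat\Z\times\widehat\Z^2$. The mirabolic Eisenstein series of $\phi$ at $s=1+\eps$ is non-negative, and is $\gg X^{3s}$ on our set. Its integral against $|\varphi|^2$ is a constant times
$$\prod_v\int_{U\backslash H(\Q_v)}|W_v'(h)|^2\phi_v((0,0,1)h)|\det h|^s\ud h.$$
The archimedean and unramified factors contribute $O(1)$ by temperedness. At $p\mid qr$ the integrand is supported where $|\det h|$ is at most a fixed power of the local conductor. So we may replace $s$ by $1$ at these places, at a cost $(qR)^{O(\eps)}$. At $s=1$ the local integral is $\asymp\|W'_p\|^2\int\phi_p$, since the Kirillov norm is $H$-invariant. We conclude by \eqref{eq:Wsum}. For column vectors apply the same argument to $\varphi({}^th^{-1})$, which has the same norm.
\end{proof}

We represent points of $[H]$ as $(x,k)$, with $k\in H(\widehat\Z)$ and $x$ in a fundamental domain for $H(\Z)$ inside a Siegel set. Let $x_1\gg x_2\gg x_3$ be the diagonal Iwasawa coordinates of $x$, scaled to have product one. The \emph{height} of $x$ is $\max(x_1,x_3^{-1})$. Let $\Phi$ be the restriction of $\Phi_0$ to heights at most $X_0$, and let $\Phi_X$ be its restriction to heights in $(X,2X]$. Lemma \ref{lem:Mass} gives
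\begin{equation}\label{eq:Norms}
\|\Phi_0\|^2\ll R^Aq^{-1+\eps},\qquad \|\Phi_X\|^2\ll R^Aq^{-1+\eps}X^{-3}.
\end{equation}

\subsection{The Geometric Side}

For a test function $f'$ on $G(\A)$, and a bounded function $\Psi$ of compact support on $[H]$, put
$$\mathcal Q(f',\Psi)=\int_{[H]}\int_{[H]}\Psi(x)\overline{\Psi(y)}\sum_{\gamma\in G(\Q)}(f'*f'^*)(x^{-1}\gamma y)\ud x\ud y.$$
This is the squared norm of the function $g\mapsto\int\Psi(x)\sum_\gamma f'(x^{-1}\gamma g)\ud x$ on $G(\Q)\backslash G(\A)$. Bessel's inequality for the continuous spectrum therefore gives
\begin{equation}\label{eq:Bessel}
\int\Bigl|\int_{[H]}\mathrm{Eis}(f'w_\nu)\Psi\Bigr|^2|\mathrm d\nu|\ll R^Aq^{3+\eps}\mathcal Q(f',\Psi).
\end{equation}
At $p\mid q_0$, the ratio $\Vol(J)/\Vol(H\cap J)$ is the proportion of generic planes. Hence
\begin{equation}\label{eq:Vol}
\int_{H(\Q_p)}f_p\ll1.
\end{equation}

\begin{lemma}\label{lem:Cusp}
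We have $\mathcal Q(f,\Phi_X)\ll(RY)^Aq^{-1+\eps}X^{-1}$.
\end{lemma}
\begin{proof}
We use Schur's test. Fix $x$ and unfold the $y$-integral to a sum over $\gamma\in G(\Q)/H(\Q)$. By \eqref{eq:Vol} each coset contributes $O(R^Aq^\eps)$. A coset is determined by the primitive integral multiples $(u,\alpha)$ and $(\eta,\beta)$ of the last column of $\gamma$ and the last row of $\gamma^{-1}$. The support conditions at the finite places force $\eta(u)+\alpha\beta=\pm1$. The real place then forces $\alpha,\beta=\pm1$ and $|x^{-1}u|,|\eta x|\ll1$. So the number of cosets is $\ll Y^A\prod_i\max(x_i,x_i^{-1})\ll Y^AX^2$. Now use \eqref{eq:Norms}.
\end{proof}

Let $\mathcal H_\ell$ be $\ell^{-3/2}$ times the characteristic function of the spherical double coset of $\diag(\ell,1,1,1)$. Let $\mathcal H$ be the sum of the $\mathcal H_\ell$ over the primes $\ell\in[\Lambda,2\Lambda]$ not dividing $qr$. Its eigenvalue $\sum_\ell\sum_j\ell^{\nu_j}$ on $E_\nu$ has modulus $\gg\Lambda^{1-\eps}$.

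\begin{lemma}\label{lem:Bulk}
We have $\mathcal Q(\mathcal H*f,\Phi)\ll(RY)^Aq^{-1+\eps}\bigl(\Lambda+\Lambda^AX_0^{-3/2}+(\Lambda X_0)^Aq^{-1/4}\bigr)$.
\end{lemma}
\begin{proof}
(1) The terms with $\gamma\in H(\Q)$ give $\langle\mathcal R\Phi,\Phi\rangle$, where $\mathcal R$ is convolution with the restriction of the kernel to $H(\A)$. The restriction of $\mathcal H_\ell$ is supported on the double cosets with exponents $(1,0,0)$ and $(-1,-1,-1)$. It therefore has norm $O(\ell^{-1/2})$ on tempered representations. The restriction of $\mathcal H_\ell*\mathcal H_\ell^*$ is $O(1)$ times the identity, plus $\ell^{-3}$ times the double cosets $(1,0,-1)$, $(2,1,1)$ and $(-1,-1,-2)$. So it has norm $O(1)$ on tempered representations.

Since $\Phi_0$ is a superposition of unitary twists of $\varphi$, these bounds and \eqref{eq:Vol} give $\langle\mathcal R\Phi_0,\Phi_0\rangle\ll R^Aq^\eps\Lambda\|\Phi_0\|^2$. Replacing $\Phi_0$ by $\Phi$ costs $(R\Lambda)^Aq^\eps\|\Phi_0\|\|\Phi_0-\Phi\|$. By \eqref{eq:Norms} we obtain the first two terms.

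(2) Put $B=R\Lambda X_0Y$. Any other $\gamma$ which contributes has an integral representative with entries $O(B^A)$, so there are $O(B^A)$ of them. Fix one, and let $(u,\alpha),(\eta,\beta)$ be integral as above. We have $(u,\eta)\neq0$ because $\gamma\notin H(\Q)$. We have $\alpha\beta\neq0$ because $\gamma_{44}(\gamma^{-1})_{44}$ is bi-$H$-invariant and $f_\infty$ is supported near $1$.

Discard the primes dividing a non-zero entry of $(u,\alpha,\eta,\beta)$. This leaves a divisor $q'\gg qB^{-A}$ of $q_0$, at each prime of which Lemma \ref{lem:Trans} applies to $\gamma$.

For $p\mid q_0$, the function $k\mapsto\Phi(xk)$ on $H(\Z_p)$ is a harmonic function $b$ on flags, since $W'_p$ is an Iwahori vector of a twist of $\St$. Let $b'$ be the function attached to $y$. The integral over $H(\Z_p)^2$ against $f_p(k^{-1}\gamma k')$ is a bounded multiple of $\langle\tilde b,\gamma\tilde b'\rangle$. Apply Lemma \ref{lem:Trans} at each $p\mid q'$, expand the tensor product, and estimate trivially at the other places. The contribution of $\gamma$ is
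$$\ll B^Aq^\eps\sum_{e\mid q'}(q'/e)^{-1/4}\|1_e\Phi\|\|\Phi\|,$$
where $1_e$ detects that the flag is special at all $p\mid e$. Lemma \ref{lem:Mass} with $X=B^{-A}$ gives $\|1_e\Phi\|^2\ll B^Aq^{-1+\eps}e^{-1}$. This yields the last term.
\end{proof}

\subsection{The Bound for Twists by Characters}

\begin{proposition}\label{prop:GL1}
We have $L(1/2+it,\Pi\otimes\chi)\ll R^Aq^{1/2-\delta}$.
\end{proposition}
\begin{proof}
Split $\Phi_0=\Phi+\sum_X\Phi_X$ dyadically. By \eqref{eq:AFE}, \eqref{eq:Bessel} and Lemmas \ref{lem:Cusp} and \ref{lem:Bulk}, some $\nu$ in our box satisfies
$$\mathcal P(it,\nu)\ll R^A\Delta^{-3/2}q^{1+\eps}\Bigl\{Y^{-1/8}+Y^A\bigl(X_0^{-1/2}+\Lambda^{-1/2}+\Lambda^AX_0^{-3/4}+(\Lambda X_0)^Aq^{-1/8}\bigr)\Bigr\}.$$
By the choice of parameters the expression in braces is $O(Y^{-1/8})$. So by \eqref{eq:Per} there is $j$ with
$$|L(1/2+it+\nu_j,\sigma)|^4\ll R^A\Delta^{-8}Y^{-1/8}q^{2+\eps}.$$
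By convexity and Cauchy's estimate, removing $\nu_j$ changes the $L$-value by $O(R^A\Delta q^{1/2+\eps})$. Both terms save a power of $q$.
\end{proof}

\section{Adjoint Lifts: The Twisted First Moment}\label{sec:Mom}

\subsection{Choice of Test Functions}

Let $T\geq2$. Let $N$ be a squarefull integer divisible by every prime $p<p_0$. We now put $R=NT$ and $q_0=q/(q,N)$. Start from the vector of $\Pi$ which is $W^*$ at $p\mid q$ and spherical at the other primes. We modify it at $p\mid N$, and choose its real component, to obtain $\varphi\in\Pi$ with Whittaker function $\otimes W_v$.

At $p^j\,\|\,N$, first apply $1-\E_{n_{12}(p^{-1}\Z_p)}$. The result is invariant under $K_0(p^2)\subset\GL_2(\Z_p)$, and its value at $\diag(y,1,1)$ is $1_{\Z_p^\times}(y)$. Then apply $\E_{n_{13}(p^{-j}\Z_p)}(\E_{n_{23}(\Z_p)}-\E_{n_{23}(p^{-1}\Z_p)})$. The restriction of $W_p$ to $\GL_2$ is now supported on $UK_0(p^j)$ and equals $1$ on $K_0(p^j)$. So $h(W_p,\rho_p)=\Vol(K_0(p^j))\sum|W'(1)|^2$, summed over a basis of the $K_0(p^j)$-fixed vectors. This is non-negative, and is $\gg p^{-j}$ when the conductor of $\rho_p$ divides $p^j$.

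Let $f_0\geq0$ be a bump function on $\GL_2(\R)$ of mass one and radius $T^{-A}$. By (F1) we can take $W_\infty(g)=\int_U(f_0*f_0^*)(ug)\overline\psi(u)\ud u$ on $\GL_2(\R)$, with Sobolev norms polynomial in $T$. Then $h(W_\infty,\rho_\infty)=\sum|(f_0W')(1)|^2\geq0$. This is $\gg1$ when $\Cond(\rho_\infty)\leq T$, because a fixed bump function in the Kirillov model of $\rho_\infty$ has Sobolev norms polynomial in $T$ \cite[\S3.2]{MV}.

For $m$ prime to $qN$, let $a_m$ be $\diag(m,1,1)$ at the primes dividing $m$ and $1$ elsewhere. Write $[z]=\diag(z,z,1)$. The period of Kwan and Wu is
$$\mathcal M(m)=\int_{\Q^\times\backslash\A^\times}\mathcal M(a_m\varphi;z)\ud^\times z,\qquad \mathcal M(\varphi;z)=\int_{\Q\backslash\A}\varphi(n_{12}(x)[z])\psi(-x)\ud x.$$
It is a Whittaker coefficient of the smooth, rapidly decreasing function $g\mapsto\int\varphi(g[z])\ud^\times z$ on $\PGL_2(\Q)\backslash\PGL_2(\A)$. We expand this function spectrally and unfold, as in \cite{Kw,Wu1}. Each $\rho$ contributes a positive multiple of
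$$\lambda_\rho(m)m^{-1/2}L(1/2,\Pi\times\rho)\prod_{v\mid qN\infty}h(W_v,\rho_v).$$
For cuspidal $\rho$ the multiple is $(qN\Cond(\rho))^{o(1)}$ and the $L$-value is non-negative, by (F3). For Eisenstein $\rho$ the $L$-value is a squared modulus. With Lemma \ref{lem:Wt} we obtain a \emph{non-negative} measure $\omega$, independent of $m$, such that
\begin{equation}\label{eq:Spec}
m^{1/2}\mathcal M(m)=\int\lambda_\rho(m)\ud\omega(\rho),\qquad \omega(\{\rho\})\gg R^{-A}q^{-1-\eps}L(1/2,\Pi\times\rho).
\end{equation}
The lower bound holds for all cuspidal $\rho$ with conductor dividing $q_0N$ and $\Cond(\rho_\infty)\leq T$.

\subsection{The Dual Side}

\begin{lemma}\label{lem:Dual}
We have $\mathcal M(m)\ll R^Aq^\eps(m^{-1+\eps}+m^Aq^{-\delta})$.
\end{lemma}
\begin{proof}
Let $W$ now denote the Whittaker function of $a_m\varphi$. Fourier expansion along $n_{13}$, and then along $n_{23}$, gives
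$$\mathcal M(a_m\varphi;z)=\sum_{a\in\Q}\sum_{b\in\Q^\times}W([bz]n_{32}(az)).$$
We first treat the range $|z|\geq1/q$. We may take $z\in y\widehat\Z^\times$ with $y\geq1/q$ real.

(1) The terms with $a=0$ contribute at most $q^\eps\prod_v\int|W_v([z])||z|^\eps\ud^\times z$. By Lemma \ref{lem:W}, Shintani's formula and (F1), this is $\ll R^Aq^{2\eps}m^{-1+\eps}$.

(2) Let $a\neq0$. At every place,
\begin{equation}\label{eq:Comm}
W_v([\beta]n_{32}(\alpha)n_{13}(x))=\psi(-\alpha x)W_v([\beta]n_{32}(\alpha)).
\end{equation}
For $p\mid q_0$, the group $I^*$ contains $n_{13}(p^{-1}\Z_p)$ and $n_{32}(p\Z_p)$. So
$$W_p([\beta]n_{32}(\alpha))=1_{p\Z_p}(\alpha)W^*([\beta]).$$
The same holds with $\Z_p$ in place of $p\Z_p$, and with the spherical function, at $p\nmid qNm$. At the primes dividing $Nm$, our vector is a combination of translates of $W^*$ or of the spherical vector. The coefficients have total mass $(Nm)^{O(1)}$, and the translating elements have height $(Nm)^{O(1)}$. It follows that $a\in q_0D^{-1}\Z$ for an integer $D\leq(Nm)^A$.

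For fixed $a$ and $z$ we apply Mellin inversion to the sum over $b$ and move to $\Re s=-1/2$. Only characters $\chi$ of conductor at most $(Nm)^A$ occur. The unramified places give the partial $L$-function $L(1+s,\Pi\otimes\chi)$. The local integrals $\int W_v([\beta]n_{32}(az))\chi(\beta)|\beta|^s\ud^\times\beta$ at the other places converge absolutely. They are $O(1)$ at each $p\mid q_0$, and $O((Nm)^A)$ in total at $p\mid Nm$. The real integral decays faster than any power of $|s|$ and of $|a|y$, with polynomial loss in $T$. This follows from (F1), integration by parts, and differentiation of \eqref{eq:Comm} in $x$. Proposition \ref{prop:GL1} now gives
$$\sum_bW([bz]n_{32}(az))\ll(Rm)^Aq^{1/2-\delta}y^{1/2}(1+|a|y)^{-2}.$$
The sum of the last factor over $a\neq0$ is $\ll(Rm)^A(qy)^{-1}$. Integrating over $y\geq1/q$ gives $(Rm)^Aq^{-\delta}$.

(3) For $|z|<1/q$ we use the automorphism $\theta(g)=w\,{}^tg^{-1}w^{-1}$, where $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\in\GL_2$. It fixes $n_{12}$ and $n_{21}$, inverts $[z]$, and exchanges the root groups $n_{13}\leftrightarrow n_{32}$ and $n_{23}\leftrightarrow n_{31}$. Let $z_0$ be the idele which is $p^2$ at each $p\mid q$ and $1$ elsewhere. Then $\theta(I^*)=[z_0]I^*[z_0]^{-1}$. For $\varphi'\in\Pi$ put $\varphi'^\sharp(g)=\varphi'(\theta(g[z_0]^{-1}))$. This is an isometry of $\Pi$, by self-duality, and
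$$\mathcal M(\varphi'^\sharp;z)=\mathcal M(\varphi';z_0/z),\qquad |z_0|=q^{-2}.$$
It preserves the finite components of our starting vector up to scalars, and preserves Sobolev norms up to constants. It turns the modifications at $p\mid N$ into others of height $N^{O(1)}$, and $a_m$ into $\diag(1,m^{-1},1)$. So (1) and (2) apply to $(a_m\varphi)^\sharp$, and give the same bound for the remaining range.
\end{proof}

\subsection{The Bounds for the First Moment}

\begin{proposition}\label{prop:GL2}
Let $\rho$ denote cuspidal representations of $\PGL_2(\A)$.
\begin{itemize}
\item[(1)] The sum of $L(1/2,\Pi\times\rho)$ over all $\rho$ with conductor dividing $q$ and $\Cond(\rho_\infty)\leq T$ is $\ll T^Aq^{1+\eps}$.
\item[(2)] For every $\rho$ we have $L(1/2,\Pi\times\rho)\ll\Cond(\rho)^Aq^{1-\delta}$.
\end{itemize}
\end{proposition}
\begin{proof}
For (1) take $m=1$ and $N$ fixed in \eqref{eq:Spec} and Lemma \ref{lem:Dual}. For (2) we may assume $\Cond(\rho)\leq q$, by convexity. Choose $N$ and $T$ so that the lower bound in \eqref{eq:Spec} applies to $\rho$, with $R\ll\Cond(\rho)^2$. Integrating \eqref{eq:Amp} against $\omega$ gives
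$$\Lambda^{2-\eps}L(1/2,\Pi\times\rho)\ll R^Aq^{1+\eps}(\Lambda^{1+\eps}+\Lambda^Aq^{-\delta}).$$
Take for $\Lambda$ a small power of $q$.
\end{proof}

\section{Triple Products: Common Reductions}

\subsection{The Trilinear Period}\label{sec:Tri}

We use the notation of Theorem \ref{thm:Main}, and may assume that the root number is $+1$. By \cite{Pr} there is a unique quaternion algebra $\mathbf B$ over $\Q$ for which all the local invariant trilinear forms exist. Its discriminant divides $d$. From now on $G=\mathbf B^\times/\mathbb G_m$, and $[G]=G(\Q)\backslash G(\A)$ carries its probability measure. We identify representations of $G$ with their Jacquet--Langlands transfers, and write $\varphi^g(x)=\varphi(xg)$.

Choose factorizable unit vectors $\varphi_i\in\pi_i$ as follows.
\begin{itemize}
\item At $\infty$ take fixed $\mathrm{SO}(2)$-eigenvectors on which the trilinear form is non-zero.
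\item At $p\nmid P$ take the spherical vectors. Where $\mathbf B$ ramifies, the $\pi_{i,p}$ are one-dimensional.
\item At any other $p\mid P$ fix an edge $\mathfrak e_p$ of the Bruhat--Tits tree. If $p\mid q_i$, take the vector fixed by its Iwahori subgroup. If $p\nmid q_i$, take the vector fixed by the stabilizer of one of its endpoints. When two of the $\pi_{i,p}$ are unramified, use different endpoints for them.
\end{itemize}

Ichino's formula \cite{Ic} expresses the squared modulus of the period of three factorizable unit vectors as a product of three factors: an absolute constant, the central $L$-value divided by the three adjoint $L$-values at $1$, and the local integrals of the product of the three matrix coefficients. Each finite local integral is divided by the corresponding ratio of local $L$-factors. Here $\PGL_2(\Z_p)$ has volume $1$, and $G(\Q_p)$ has volume $2/(p-1)$ if it is compact. For our vectors the local integral at each $p\mid P$ is $\asymp p^{-1}$ \cite{Wo}. Hence
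\begin{equation}\label{eq:Ichino}
L(1/2,\pi_1\times\pi_2\times\pi_3)\ll P^{1+\eps}|I|^2,\qquad I:=\int_{[G]}\varphi_1\varphi_2\varphi_3.
\end{equation}

Every function that we expand spectrally below is invariant under a compact subgroup of $G(\A_{\mathrm{fin}})$ with reduced norms covering $\widehat\Z^\times$. So the only one-dimensional representation which occurs is the trivial one. We call the cuspidal and unitary Eisenstein representations \emph{generic}.

\subsection{Spectral Coefficients}

Let $\pi$ be one of the $\pi_i$, of level $q$. In this subsection $\varphi$ and $\varphi'$ are obtained from $\varphi_i$ by replacing its real component with $\mathrm{SO}(2)$-eigenvectors from a fixed finite set.

\begin{lemma}\label{lem:Coef}
Let $D$ be a multiple of $q$, and let $g\in\prod_{p\mid D}G(\Q_p)$. Let $\varphi''$ be a factorizable unit $\mathrm{SO}(2)$-eigenvector in a generic $\rho$. Suppose that at each $p\nmid D$ it is fixed by the same maximal compact subgroup as $\varphi$. Then
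$$|\langle\varphi^g\overline{\varphi'},\varphi''\rangle|^2\ll(D\Cond(\rho))^\eps\Cond(\rho_\infty)^{-M}|L(1/2,\rho)L(1/2,\Ad\pi\times\rho)|\prod_{p\mid D}I_p,$$
where:
\begin{itemize}
\item[(1)] $I_p\ll p^{-1}$ for every $p\mid q$;
\item[(2)] $I_p\ll p^{-2}$ if $p\mid q$ and the edges $g_p\mathfrak e_p$, $\mathfrak e_p$ are distinct and adjacent;
\item[(3)] $I_p\ll p^{Aj}$ if $p\nmid q$ and the three vectors are fixed by a principal congruence subgroup of level $p^j$.
\end{itemize}
\end{lemma}
\begin{proof}
We use Ichino's formula and (F3). For Eisenstein $\rho$ we use its Rankin--Selberg analogue \cite[\S3.4, \S4.4]{MV}, with the lower bound for Dirichlet $L$-functions on the line $\Re s=1$. Let $I_v$ be the integral of the modulus of the product of the three matrix coefficients.

Since $\pi_\infty$ is square integrable, $I_\infty\ll1$. A power of the Casimir operator maps $\varphi^g\overline{\varphi'}$ to a finite sum of products of the same kind, which gives the factor $\Cond(\rho_\infty)^{-M}$. Part (1) follows from Cauchy--Schwarz, as the formal degree of $\pi_p$ is $\asymp p$. Part (3) follows from the standard decay of matrix coefficients.

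For (2), let $\mathfrak e,\mathfrak e'$ be the two edges and $x$ their common vertex. The matrix coefficient attached to $\mathfrak e$ has modulus $p^{-\mathrm{dist}(\mathfrak e,h\mathfrak e)}$ at $h$. The set of $h$ with $\mathrm{dist}(x,hx)=n$ has volume $O(p^n)$. On it we have $\mathrm{dist}(\mathfrak e,h\mathfrak e)=n+1$, less one for each of $\mathfrak e$ and $h\mathfrak e$ that lies on the geodesic from $x$ to $hx$. For $n=0$ we instead subtract one when $h\mathfrak e=\mathfrak e$. At each end of the geodesic such a coincidence has probability $O(p^{-1})$, and it concerns at most one of the two edges. For $n=0$ both edges are fixed with probability $O(p^{-2})$. So the product of the two coefficients has mean $O(p^{-2n-2})$ on this set. Summing over $n$ gives (2).
\end{proof}

For each $p\mid P/d$ let $K_p$ be the stabilizer of an endpoint of $\mathfrak e_p$. For $n\mid P/d$ put $K_n=\prod_{p\mid n}K_p$ and $\E_n=\E_{K_n}$.

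\begin{lemma}\label{lem:L4}
For any choice of the endpoints, $\|\E_{q/d}|\varphi|^2\|^2\ll q^\eps d^{1/4-\delta}$.
\end{lemma}
\begin{proof}
Expand spectrally. The constant function contributes $O(1)$. The generic $\rho$ which occur have conductor dividing $d$, with $O(d^\eps)$ basis vectors each. By Lemma \ref{lem:Coef} (1) and (F3), the cuspidal part is
$$\ll q^{-1+\eps}d^{1/4-\delta}\sum_\rho\Cond(\rho_\infty)^{-M}L(1/2,\Ad\pi\times\rho)\ll q^{2\eps}d^{1/4-\delta},$$
by Proposition \ref{prop:GL2} (1). The Eisenstein $\rho$ are unramified, since $d$ is squarefree. They contribute $O(q^\eps)$ by convexity.
\end{proof}

\subsection{A Second Application of Cauchy--Schwarz}

Write
$$q_1=dan_1,\qquad q_2=dan_2,\qquad da=\gcd(q_1,q_2).$$
Choose the endpoints so that $K_a$ fixes $\varphi_3$, $K_{n_1}$ fixes $\varphi_2$, and $K_{n_2}$ fixes $\varphi_1$. Then
$$I=\int F\varphi_3,\qquad F:=\E_a(\varphi_1\varphi_2).$$
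Let $t\in G(\A_{\mathrm{fin}})$ be trivial at the primes dividing $P$. For $k\in K_a$, $k'\in K_{n_i}$ and $i=1,2$, define
$$U_i(tk)=\E_{n_i}\bigl(\varphi_i^{tk}\overline{\varphi_i}\bigr),\qquad V_i(k')=\E_a\bigl(\varphi_i\overline{\varphi_i^{k'}}\bigr).$$

\begin{lemma}\label{lem:CS}
We have
\begin{equation}\label{eq:UU}
\langle F^t,F\rangle=\int_{K_a}\int_{[G]}U_1(tk)U_2(tk)\ud k.
\end{equation}
For $m$ prime to $P$, the numbers $N_i(m):=\int_{K_{n_i}}\langle T_mV_i(k'),V_i(k')\rangle\ud k'$ are non-negative, and
$$|\langle T_mF,F\rangle|^2\leq N_1(m)N_2(m).$$
\end{lemma}
\begin{proof}
The left side of \eqref{eq:UU} is the integral of $(\varphi_1^{tk}\overline{\varphi_1})(\varphi_2^{tk}\overline{\varphi_2})$ over $K_a\times[G]$. The second factor is $K_{n_1}$-invariant, so we may average the first over $K_{n_1}$. In the same way we may then average the second over $K_{n_2}$. This proves \eqref{eq:UU}.

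Next, the integrals $\int_{K_a}\|U_i(tk)\|^2\ud k$ and $\int_{K_{n_i}}\langle V_i(k')^t,V_i(k')\rangle\ud k'$ are equal. Indeed, both are the integral of
$$\varphi_i^{tk}\cdot\overline{\varphi_i}\cdot\overline{\varphi_i^{tkk'}}\cdot\varphi_i^{k'}$$
over $K_a\times K_{n_i}\times[G]$. Finally $T_m$ is $m^{-1/2}$ times a sum of translations by elements $t$, and we apply Cauchy--Schwarz in all the variables.
\end{proof}

Let $\mu_i$ be the spectral measure of $V_i(k')$, averaged over $k'$. Thus $N_i(m)=\int\lambda_\rho(m)\ud\mu_i(\rho)$. By Cauchy--Schwarz on $K_a$ we have, for $\varphi,\varphi'$ as in Lemma \ref{lem:Coef},
$$\int_{K_{n_i}}\bigl\|\E_a\bigl(\varphi\,\overline{\varphi'^{k'}}\bigr)\bigr\|^2\ud k'\leq\bigl\langle\E_{an_i}|\varphi|^2,\E_{an_i}|\varphi'|^2\bigr\rangle.$$
Applying powers of the Casimir operator to $V_i(k')$ and using Lemma \ref{lem:L4}, we deduce
\begin{equation}\label{eq:Total}
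\int\Cond(\rho_\infty)^M\ud\mu_i(\rho)\ll P^\eps d^{1/4-\delta}.
\end{equation}

\section{Triple Products: The Three Cases}

\subsection{Large Common Divisor}

\begin{proposition}\label{prop:I}
We have $|I|^2\leq\|F\|^2\ll P^\eps d^{1/4-\delta}$.
\end{proposition}
\begin{proof}
Combine Lemma \ref{lem:CS} for $m=1$ with \eqref{eq:Total}.
\end{proof}

In the other two cases we use the amplifier \eqref{eq:Amp} for $\pi_3$. It gives
\begin{equation}\label{eq:AmpI}
\Lambda^{2-\eps}|I|^2\ll\|\mathcal AF\|^2\ll\Lambda\|F\|^2+\sum_{m>1}|c_m|\,|\langle T_{m^j}F,F\rangle|.
\end{equation}

\subsection{Two Levels in General Position}

\begin{proposition}\label{prop:II}
With $n=\min(n_1,n_2)$ we have $|I|^2\ll P^\eps d^An^{-\delta}$.
\end{proposition}
\begin{proof}
Say $n=n_1$. By Proposition \ref{prop:I} we may assume $n\geq P^\eps$. Take $\Lambda=n^{1/3}$ and $X=\Lambda^2$. Since $N_i\geq0$, we may use Lemma \ref{lem:CS} and then extend the sum in \eqref{eq:AmpI} to all $m$ prime to $P$. That sum is therefore $\ll(\mathcal S_1\mathcal S_2)^{1/2}$, where
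$$\mathcal S_i=\int S(\rho)\ud\mu_i(\rho),\qquad S(\rho)=\sum_{(m,P)=1}\lambda_\rho(m^j)e^{-m/X}.$$

The trivial representation has $S(\rho)\ll X^{2+\eps}$. Its mass is $\int|\langle\varphi_i,\varphi_i^{k'}\rangle|^2\ud k'=n_i^{-1}$, because $\varphi_i$ generates an irreducible representation of $K_{n_i}$ of dimension $n_i$. So it contributes $O(Xn^{-1/3+\eps})$ to each $\mathcal S_i$.

For generic $\rho$, the Dirichlet series of $\lambda_\rho(m^j)$ is $L(s,\rho)$ or $L(s,\Ad\rho)/\zeta(2s)$, with the Euler factors at $P$ removed. Hence $S(\rho)\ll X(P\Cond(\rho_\infty))^\eps$ by (F3). With \eqref{eq:Total} this gives $\mathcal S_2\ll P^\eps dX$. It remains to prove
\begin{equation}\label{eq:Goal}
\mathcal S_1\ll P^\eps d^AXn^{-\delta}.
\end{equation}
By \eqref{eq:Total} we may discard all $\rho$ with $\Cond(\rho_\infty)>n$.

The generic $\rho$ in the support of $\mu_1$ have conductor dividing $dn^2$. For each $k'$ they contribute $O(P^\eps)$ basis vectors. At $p\mid n$ the element $k'_p$ fixes $\mathfrak e_p$ with probability $(p+1)^{-1}$, and otherwise moves it to an adjacent edge. So by Lemma \ref{lem:Coef} (1) and (2), the density of $\mu_1$ with respect to the Plancherel measure is
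\begin{equation}\label{eq:Dens}
\ll P^\eps\Cond(\rho_\infty)^{-M}\frac{|L(1/2,\rho)L(1/2,\Ad\pi_1\times\rho)|}{adn^2}.
\end{equation}

\emph{Eisenstein series.} These are attached to characters $\chi$ of conductor dividing $n$. The conductor of $\Ad\pi_1\otimes\chi$ divides $q_1^2n$. The approximate functional equation and orthogonality of characters give
$$\sum_\chi|L(1/2+it,\Ad\pi_1\otimes\chi)|^2\ll P^\eps(1+|t|)^Aq_1n^{1/2}.$$
Also $|L(1/2+it,\chi)|^2\ll(1+|t|)n^{1/2-\delta}$. As $q_1=adn$, the Eisenstein spectrum has mass $O(P^\eps n^{-\delta})$, which suffices for \eqref{eq:Goal}.

\emph{Exceptional cusp forms.} The conductor of $\Ad\pi_1\times\rho$ divides $(ad)^4n^6$. In \eqref{eq:Dens} use convexity for this $L$-function, and subconvexity for $L(1/2,\rho)$. This gives an absolute $\delta_0>0$ with
\begin{equation}\label{eq:Atom}
\mu_1(\{\rho\})\ll P^\eps d\,n^{-\delta_0}.
\end{equation}
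If $\rho$ is not dihedral put $\rho'=\Ad\rho$. Otherwise write $\Ad\rho=\eta\boxplus\rho'$, where $\eta$ is a quadratic character of conductor dividing $4dn$ and $\rho'$ has central character $\eta$. Put $Q=(2dn)^{20}$. Call $\rho$ \emph{exceptional} if $\rho'$ is not cuspidal, or if $L(s,\rho)L(s,\rho')$ has a zero in $\Re s\geq1-\kappa$, $|\Im s|\leq Q$.

A non-cuspidal $\rho'$ is a sum of two quadratic characters unramified outside $dn$. Moreover $\rho'$ determines $\rho$ up to a twist by such a character \cite{Ra}. So (F4) shows that there are $O(P^\eps Q^{A\kappa})$ exceptional $\rho$. Fix $\kappa$ small in terms of $\delta_0$. By \eqref{eq:Atom} their total mass is $O(P^\eps d^An^{-\delta_0/2})$, which again suffices.

\emph{The other cusp forms.} For these, Littlewood's argument with the Borel--Carath\'eodory and three circles theorems gives $L(s,\rho),L(s,\rho')\ll Q^\eps$ in $\Re s\geq1-\kappa/2$, $|\Im s|\leq Q/2$. In the dihedral case convexity gives $L(s,\eta)\ll(dn|s|)^{\kappa/4+\eps}$ there. Shifting the contour, we obtain
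$$S(\rho)\ll P^\eps X^{1-\kappa/2}(dn)^{\kappa/4}\ll P^\eps dXn^{-\kappa/12}.$$
Together with \eqref{eq:Total} this proves \eqref{eq:Goal}.
\end{proof}

\begin{remark}
The zeros of $L(s,\eta)$ cannot be handled by (F4), because one character $\eta$ may belong to very many $\rho$. This is why we take $X$ larger than $n^{1/2}$, and why we sum over all integers $m$.
\end{remark}

\subsection{One Small Level}

\begin{proposition}\label{prop:III}
We have $|I|^2\ll q_1^AP^{-\delta}$.
\end{proposition}
\begin{proof}
Let $t$ occur in $T_m$, and let $k\in K_a$. The mean of $U_i=U_i(tk)$ is $\langle\varphi_i^{tk},\varphi_i\rangle$. By temperedness its modulus is at most the Harish-Chandra function $\Xi(t)$. So by \eqref{eq:UU} the means contribute at most $m^{-1/2}\sum_t\Xi(t)^2\ll m^{-1/2+\eps}$ to $\langle T_mF,F\rangle$.

Let $U_i^0$ be $U_i$ minus its mean. Each $U_i$ is invariant under a congruence subgroup of level $(q_1m)^{O(1)}$ in a maximal compact subgroup; for $U_2$ this is because we have averaged over $K_{n_2}$. Expand spectrally and apply Lemma \ref{lem:Coef} (1) and (3). For $U_1$ use convexity. For $U_2$ use Proposition \ref{prop:GL2} (2) on the cuspidal spectrum and Proposition \ref{prop:GL1} on the continuous spectrum. We get
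$$\|U_1^0\|\ll(q_1m)^A,\qquad \|U_2^0\|\ll(q_1m)^Aq_2^{-\delta}.$$

Let $r$ be the product of the primes dividing $q_3$ but not $q_1q_2$. At $p\mid r$ the functions $U_1$ and $U_2$ are invariant under the stabilizers of two adjacent vertices. Averaging from one vertex to the other is the operator $p^{1/2}(p+1)^{-1}T_p$, which has norm $O(p^{-1/2+7/64})$ on the generic spectrum. Hence $\int U_1^0U_2^0\ll r^{-1/3}\|U_1^0\|\|U_2^0\|$. Since $P\leq q_1q_2r$, we conclude that
$$\langle T_mF,F\rangle\ll m^{-1/2+\eps}+(q_1m)^AP^{-\delta}\qquad(m\geq1,\ (m,P)=1).$$
Insert this in \eqref{eq:AmpI}, with $\Lambda$ a small power of $P$.
\end{proof}

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
By \eqref{eq:Ichino} it suffices to show $|I|^2\ll d^{1/4}P^{-\delta}$. The three propositions hold for every ordering of the forms. Suppose that $q_1$ is the smallest level. Choose $\eta>0$ small, and then $\eta'>0$ small in terms of $\eta$.

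If $q_1\leq P^\eta$, apply Proposition \ref{prop:III}. If $d\geq P^{\eta'}$, apply Proposition \ref{prop:I}. Otherwise
$$\frac{q_1}{(q_1,q_2)}\cdot\frac{q_1}{(q_1,q_3)}\geq\frac{q_1}{d}\geq P^{\eta/2}.$$
After exchanging $\pi_2$ and $\pi_3$ if necessary, we have $n_2\geq n_1\geq P^{\eta/4}$, and Proposition \ref{prop:II} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RS}]
Take $G=\PGL_2$ and $q_1=1$. Let $E^*(s)$ be a fixed archimedean derivative of the completed level one Eisenstein series at $1/2+s$. Its only possible poles are simple ones at $s=\pm1/2$. Place $E^*(s),\varphi_2,\varphi_3$ on the trees as in \S\ref{sec:Tri}. The classical unfolding gives the local factor $\pm p^{1/2+s}(p+1)^{-1}L_p(1/2+s,\pi_2\times\pi_3)$ at each $p\mid P$. Thus
$$\mathcal P(s):=\int_{[G]}E^*(s)\varphi_2\varphi_3=c\,P^sZ_\infty(s)L(1/2+s,\pi_2\times\pi_3),\qquad |c|=P^{-1/2+o(1)}.$$
Choose the archimedean data so that $Z_\infty(it)\neq0$. By convexity, $\mathcal P(s)\ll P^\eps$ for $|\Re s|\leq1/4$, with polynomial growth in $s$. For $Y\geq1$ put
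$$\Theta=\frac1{2\pi i}\int_{\Re s=0}E^*(s)\,\frac{Y^{s-it}-Y^{it-s}}{s-it}\,e^{(s-it)^2}\,\frac{1-4s^2}{1+4t^2}\ud s.$$
Shifting to $\Re s=\pm1/4$ gives $\mathcal P(it)=\int\Theta\varphi_2\varphi_3+O(P^\eps Y^{-1/4})$. Shifting further in the constant term of $E^*(s)$ shows that $\Theta$ is rapidly decreasing, with $\|\Theta\|_\infty\ll Y^A$.

The function $\Theta$ is spherical at every prime and lies in the tempered continuous spectrum. So the proof of Proposition \ref{prop:III} applies with $\Theta$ in place of $\varphi_1$: the mean of $U_1$ is $\ll Y^A\Xi$, and $\|U_1^0\|\ll Y^A$ trivially. It gives $\int\Theta\varphi_2\varphi_3\ll Y^AP^{-\delta}$. We conclude by taking for $Y$ a small power of $P$.
\end{proof}

\end{document}
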